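\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sm}{\smallsetminus}

\title[Deciding transverse equivalence and tightness]{Deciding transverse equivalence and tightness for hyperbolic knots and their surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give an algorithm which decides whether two hyperbolic Legendrian knots, or two null-homologous hyperbolic transverse knots, in closed tight contact 3-manifolds are related by a contactomorphism. The same method decides tightness. For each one-cusped hyperbolic 3-manifold we compute a finite set of slopes, and on every other Dehn filling we decide whether a given contact structure is tight and list the tight contact structures up to isotopy.
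\end{abstract}

\maketitle

\section{Introduction}

The classical invariants of a transverse knot do not determine it. The first examples are due to Birman and Menasco \cite{bm} and to Etnyre and Honda \cite{eh2}, and many more have been found with the invariant $\widehat\theta$ in link Floer homology \cite{ost,not}. Baldwin's comultiplication map \cite{bald}, for instance, shows that the braids with $\widehat\theta\neq0$ form a monoid, and this yields infinitely many prime link types which are not transversely simple. Such arguments can separate two knots, but they are silent when the invariants agree.

One would like a procedure which always answers. For the standard contact 3-sphere, Dynnikov and Prasolov \cite{dp1,dp2} found one. Their proof is built on grid diagrams, and on the interplay between the standard contact structure and its mirror image. Our first theorem removes the restriction on the ambient manifold, for knots with hyperbolic complement. Knots are oriented, and contactomorphisms preserve coorientations.

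\begin{theorem}\label{thm:knots}
There is an algorithm which takes two hyperbolic Legendrian knots, or two null-homologous hyperbolic transverse knots, in closed tight contact $3$-manifolds, and decides whether some contactomorphism carries one to the other.
\end{theorem}

Behind this problem lies a more basic one: to decide whether a contact structure is tight. An overtwisted disk can be found by searching, so the difficulty is to know when to stop. Honda \cite{glue} solved the problem for handlebodies. Colin, Giroux and Honda \cite{cgh} proved that a closed atoroidal manifold carries only finitely many tight contact structures, but their proof does not say which of the candidates it produces are tight, or which are isotopic. The Heegaard Floer contact invariant certifies tightness in many cases, but not in all \cite{ghi}. Complete classifications on closed hyperbolic manifolds are known only for special families, such as many of the surgeries on the figure eight knot \cite{cm}.

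\begin{theorem}\label{thm:closed}
Let $X$ be a compact oriented $3$-manifold whose boundary is a torus and whose interior is hyperbolic. One can compute from $X$ a finite set $E$ of slopes with the following property. There is an algorithm which, given $X$ and a slope $\mu\notin E$,
\begin{enumerate}
\item decides whether a given contact structure on the Dehn filling $X(\mu)$ is tight,
\item decides whether two tight contact structures on $X(\mu)$ are isotopic, and
\item lists the tight contact structures on $X(\mu)$, one from each isotopy class.
\end{enumerate}
\end{theorem}

\begin{corollary}
For every hyperbolic knot $K\subset S^3$, the number of isotopy classes of tight contact structures on $S^3_r(K)$ is a computable function of $r\in\mathbb{Q}$.
\end{corollary}

(The finitely many exceptional values, which may be infinite, do not affect computability.) To our knowledge, Theorem \ref{thm:closed} is the first general procedure for recognizing and classifying tight contact structures on closed hyperbolic manifolds. We do not decide tightness on \emph{all} closed 3-manifolds, since our method says nothing about the slopes in $E$. Note also that Theorem \ref{thm:knots} concerns contactomorphisms. In the standard 3-sphere this is the same as isotopy \cite{el}, but in general isotopy is a finer relation.

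Here is the idea of the proof. Cut $X$ into ideal polyhedra and make the edges Legendrian. The complement of the edges is a handlebody, where Honda's algorithm applies. An overtwisted disk in $X$, or an isotopy between two contact structures, shows up in this handlebody once the edges have been stabilized enough, and we must bound the number of stabilizations. We do this by reducing peaks. A combinatorial lemma about a curve on a sphere shows that when there are many ways to destabilize the edges, they all lead to the same place. When there are few, the dividing curves wind around a surface of Euler characteristic zero. Hyperbolic geometry forces this surface to be parallel to the boundary, and we can then unwind the curves directly.

Several ingredients have earlier sources. That efficient dividing sets spiral around normal tori is a discovery of \cite{cgh}. The reduction of peaks is modeled on thin position and almost normal surfaces \cite{th}, and commuting destabilizations are central in \cite{dp1}. We use angle structures as Casson and Lackenby do \cite{lack}, and we obtain the set $E$ from Hatcher's argument on boundary slopes \cite{hat}. Proposition \ref{prop:transverse} adds a uniqueness statement to an existence result of Etnyre \cite{et} for Legendrian approximations.

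\subsection*{Organization}
Section \ref{sec:convex} reviews convex surfaces and reduces the transverse problem to the Legendrian one. Section \ref{sec:states} sets up the combinatorial model. Section \ref{sec:many} treats the case of many destabilizations, and Sections \ref{sec:few} and \ref{sec:cusp} treat the case of few. The main theorems are proved in Section \ref{sec:proofs}.

\section{Convex surfaces, Legendrian and transverse knots}\label{sec:convex}

Contact structures are positive and cooriented. We use convex surface theory as in \cite{gir,h1,glue,eh1}, and in particular the following facts.

\begin{enumerate}
\item[(C1)] A ball with convex boundary carries a tight contact structure if and only if the dividing set is connected, and this structure is unique up to isotopy rel boundary \cite{el}. A convex surface in a tight manifold has no contractible dividing curve, unless it is a sphere with connected dividing set.
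\item[(C2)] Attaching a bypass along an arc changes the dividing set by the \emph{bypass move}. If the arc lies in a disk which meets the dividing set in a single arc, then the move either creates a contractible curve or is trivial. Trivial bypasses always exist, and attaching one does not change the contact structure. Two bypasses attached along one arc from opposite sides form an overtwisted disk.
\item[(C3)] Let a convex surface have Legendrian boundary on a standard neighborhood of a Legendrian curve, with negative twisting. A boundary-parallel dividing arc (other than the only dividing arc of a disk) gives a bypass, and attaching it gives a standard neighborhood of a destabilization. Every destabilization is given by a bypass along a Legendrian ruling.
\item[(C4)] Two convex surfaces with the same Legendrian boundary which are isotopic rel boundary are related by a sequence of bypass attachments. This is Colin's isotopy discretization; see \cite{glue}.
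\end{enumerate}

Let $X$ have convex torus boundary. Two contact structures on $X$ are \emph{equivalent} if they are isotopic rel boundary after a Dehn twist along a boundary-parallel torus. A contact structure has \emph{peripheral torsion} if it contains a boundary-parallel copy of
\[(T^2\times[0,2\pi],\ \ker(\cos z\,dx-\sin z\,dy)).\]
In that case every extension to a Dehn filling is overtwisted, since some torus in this layer is foliated by Legendrian meridians.

The next lemma is a standard form of the theorem of Fuchs and Tabachnikov \cite{ft}; see also \cite{dg}.

\begin{lemma}\label{lem:ft}
Let $L$ be a knot, or a system of properly embedded arcs, which is Legendrian for two contact structures $\xi_0$ and $\xi_1$ that agree near the boundary of the ambient manifold.
\begin{enumerate}
\item If $\xi_0$ and $\xi_1$ are isotopic rel boundary, then after stabilizing $L$ enough in each, the contact structures on the exterior are isotopic rel boundary (for arcs) or equivalent (for a knot in a closed manifold).
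\item $\xi_0$ is overtwisted if and only if some stabilization of $L$ has overtwisted exterior.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), Gray's theorem gives a smooth isotopy between two Legendrian copies of $L$ in $\xi_0$. Break it into moves of one short arc inside a Darboux ball, with Legendrian intermediate positions. In such a ball, the two unknotted Legendrian arcs are isotopic after stabilization \cite{ft}. The choice of isotopy does not matter, because a diffeomorphism of a ball fixing the boundary and an unknotted arc is isotopic to the identity relative to both. For (2), isotope $L$ smoothly off an overtwisted disk, take a Legendrian approximation, and argue in the same way.
\end{proof}

Two Legendrian knots have isotopic transverse pushoffs if and only if they become isotopic after negative stabilizations \cite{efm,eh1}. We need a bound on the number of these.

\begin{proposition}\label{prop:transverse}
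Let $T$ be a transverse knot with Seifert surface $\Sigma$ in a tight contact manifold. Any two Legendrian approximations of $T$ with $tb=n\le sl(T)+\chi(\Sigma)-3$ are Legendrian isotopic.
\end{proposition}

\begin{proof}
The two approximations have a common negative stabilization. So it suffices to show that an approximation $L$ with $tb(L)<n$ has only one negative destabilization. Since $sl=tb-rot$, we have $-rot(L)\geq4-\chi(\Sigma)$.

Make $\Sigma$ convex with boundary $L$. For a region $R$ cut out by the dividing set, let $e(R)=\chi(R)-c/4$, where $c$ is the number of corners of $R$. Then
\[e(\Sigma_+)+e(\Sigma_-)=\chi(\Sigma),\qquad e(\Sigma_+)-e(\Sigma_-)=rot(L).\]
By (C1), $e(R)\le0$ unless $R$ is a bigon, in which case $e(R)=1/2$. Hence the number of negative bigons is at least $2e(\Sigma_-)=\chi(\Sigma)-rot(L)\geq4$.

Each negative bigon gives a negative destabilization of $L$. Two bigons on one surface give the same knot, namely the negative stabilization of the knot obtained by removing both. A bypass move involves at most three dividing curves, so it leaves some negative bigon intact. Every negative destabilization comes from a bigon on some convex surface isotopic to $\Sigma$, and (C4) completes the proof.
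\end{proof}

Finally, a word on input. A contact structure may be given by an open book, a contact surgery diagram, or any other finite description from which a contact form can be computed to any $C^1$ accuracy. If two such structures are isotopic, relative to a fixed boundary germ, then a search will confirm it. Indeed, a path of contact forms can be replaced by a piecewise linear path with vertices in a countable dense family, and the contact condition along such a path is open and verifiable. Overtwistedness can be confirmed in the same way. When we find something ``by search'', we mean a search of this kind which is known to succeed.

\section{Polyhedra and states}\label{sec:states}

From now on $X$ is as in Theorem \ref{thm:closed}. By Epstein and Penner \cite{ep} and Rivin \cite{riv}, $X$ is a union of truncated ideal polyhedra, which we call \emph{cells}, with the following properties. The truncations tile $\partial X$ by convex Euclidean polygons, and the edges of the cells have angles $\theta\in(0,\pi)$ such that:
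\begin{enumerate}
\item[(A1)] the angles around each edge of $X$ add up to $2\pi$;
\item[(A2)] along an embedded cycle in the dual graph of a cell, $\sum(\pi-\theta)\geq2\pi$, with equality exactly when the cycle surrounds a single vertex.
\end{enumerate}
The conditions on the angles are linear, so we can find such a decomposition, with angles in $\pi\mathbb{Q}$, by enumeration.

Remove a thin open neighborhood of each edge $e$. What remains is a handlebody $H$, whose boundary contains an annulus $A_e$ for each edge. The faces are disks which cut $H$ into the cells. The boundary of a face alternates between \emph{interior sides}, which run along the annuli, and \emph{boundary sides}, which lie in $\partial X$. The interior sides cut the annuli into \emph{strips}.

\subsection*{Models}
Let $\Gamma_\partial\subset\partial X$ be a pair of parallel essential curves passing through all ends of edges. Extend it to a dividing set on $\partial H$ by two negatively twisted helices in each $A_e$, and arrange that it crosses every side at least four times. For a vector $t=(t_e)$ of non-negative integers, let $\Gamma_t$ be the result of adding $t_e$ more negative twists in each $A_e$.

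A \emph{model} is a vector $t$ together with an isotopy class of contact structures on $H$ with dividing set $\Gamma_t$. Gluing in standard neighborhoods of Legendrian edges turns a model into a contact structure on $X$. Every contact structure on $X$ with dividing set $\Gamma_\partial$ arises in this way, and stabilizing the edge $e$ raises $t_e$ by one.

We work in two settings. In the \emph{fixed setting}, $\Gamma_\partial$ is fixed, the \emph{tubes} are the annuli $A_e$, and the \emph{height} of a model is $|t|=\sum t_e$.

In the \emph{filled setting}, we are given a slope $\mu$ which is not parallel to a boundary side, and we regard $\partial X$ as the boundary of a standard neighborhood of the Legendrian core of $X(\mu)$. Foliate $\partial X$ by straight meridians, and perturb the tiling so that the ends of edges lie on different meridians. Take $\Gamma_\partial$ to be a pair of helices, very close to the meridians, which twist negatively with respect to every boundary side. Fix an annulus $A_0$ of meridians containing no end of an edge, and allow $m\geq0$ further negative twists in $A_0$. Stabilizing the core raises $m$ by one. Here $\partial X$ also counts as a tube, and the height is the pair $(m,|t|)$, ordered lexicographically. We will only examine heights with $m$ large.

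A tube is \emph{active} if it is $A_e$ with $t_e\geq10$, or if it is $\partial X$ in the filled setting.

\subsection*{States}
Make the faces convex with Legendrian boundary. The dividing arcs in the faces are called \emph{chords}, and a \emph{state} consists of the twisting numbers together with the dividing set of each face. A state is \emph{allowable} if, after rounding corners, every cell has connected dividing set. By (C1), an allowable state determines a model, and a model with a non-allowable state is overtwisted.

We view everything from inside a cell. Draw a side vertically, and number the points in which it meets $\Gamma_t$ by consecutive integers, so that the ends of chords sit at half-integers. After reflecting all pictures if necessary, the usual rules \cite{h1} read as follows.
\begin{enumerate}
\item[(R)] A dividing curve traveling to the right drops by $1/2$ whenever it passes from $\partial H$ to a face or from a face to $\partial H$.
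\item[(B)] The bypass move along a vertical arc through the points $p-1,p,p+1$ joins $p$ to $p+1$ on the left, joins $p-1$ to $p$ on the right, and joins $p-1$ on the left to $p+1$ on the right.
\item[(H)] Following a helix once around a tube, to the right, raises its position by $2$.
\end{enumerate}

A \emph{triple} is an arc which meets the dividing set at its two ends and at one interior point. Consider a triple on the boundary of a cell in an allowable state. It is \emph{available} if the cell contains a bypass attached along it. By (B), (C1) and (C2), this holds exactly when the dividing curve, followed to the right from the middle point, meets the top point before the bottom point. So availability depends only on the cyclic order of the three points.

Two disjoint triples in a cell \emph{interleave} if their six points alternate along the dividing curve. Removing a bypass reverses the cyclic order of the three arcs into which its triple cuts the curve, and preserves the orientation of each. Hence \emph{two disjoint available triples which do not interleave have disjoint bypasses}.

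If a triple crossing three chords of a face is available on one side, we may push the face across the bypass. This is a \emph{face move}. It is \emph{fatal} if, once the bypass is removed, the same triple is available on the other side of the face. A face move which is not fatal leads to an allowable state of the same model.

\begin{theorem}[Honda {\cite[Section 3]{glue}}]\label{thm:honda}
The model of an allowable state is overtwisted if and only if some sequence of face moves ends in a fatal one. Two states of a tight model are related by face moves. In particular, the tight models with given twisting numbers can be listed.
\end{theorem}

Honda's proof, an application of (C4), works for any system of disks cutting $H$ into balls.

For each side on a tube, push the side slightly into $\partial H$ in both directions. We call the resulting arcs \emph{tracks}, omitting those on a tube with no added twists. The number of tracks is at most a constant $M$ which depends only on the decomposition. Except in face moves, ``triple'' will mean three consecutive points on a track or on the corresponding side. By (C3), removing a bypass $B$ along a triple from a model $y$ destabilizes the tube, and every destabilization arises in this way. We write $y\sm B$ for the result.

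A \emph{fold} is a chord with both ends on the same side of a tube. An innermost fold gives a bypass lying in the face, and this bypass is parallel to that of an available triple on a neighboring track.

\section{States with many destabilizations}\label{sec:many}

We organize the reduction of peaks as a problem of extending functions. Fix a height $h$. A \emph{valuation below $h$} is a function $v$ from the models of height less than $h$ to a set with a distinguished element $\bot$, such that:
\begin{enumerate}
\item[(V1)] $v(y)=\bot$ if $y$ is overtwisted;
\item[(V2)] $v(y)=v(y\sm B)$ for every bypass $B$ in $y$ attached along a triple.
\end{enumerate}
In the filled setting we also require:
\begin{enumerate}
\item[(V0)] if $y$ has smaller $m$ than $h$ does, then $v(y)$ depends only on the equivalence class of the contact structure on $X$, and is $\bot$ if that structure is overtwisted.
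\end{enumerate}
This gives a meaning to $v(y\sm B)$ when $B$ is attached to $\partial X$.

Fix such a $v$. In an allowable state of a model $y$ of height $h$, the \emph{value} of an available triple with bypass $B$ is $v(y\sm B)$. By (C1), it does not depend on the choice of $B$ in the cell.

\begin{lemma}\label{lem:extend}
Suppose that each allowable state $s$ of height $h$ is assigned an element $v(s)$ such that:
\begin{enumerate}
\item every available triple of $s$ has value $v(s)$;
\item $v(s)$ is unchanged by face moves which are not fatal;
\item $v(s)=\bot$ if $s$ admits a fatal move.
\end{enumerate}
Then $v$ extends to height $h$, satisfying {\rm(V1)} and {\rm(V2)}, so that $v(y)=v(s)$ for every allowable state $s$ of $y$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm:honda}, all states of a tight model have the same value, and all allowable states of an overtwisted model have value $\bot$. This defines the extension and gives (V1).

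Let $B$ be a bypass along a triple. If the complement of $B$ in $H$ is overtwisted, both sides of (V2) are $\bot$. Otherwise choose the faces so that $B$ lies in one of them. The cells then lie in the complement of $B$, so the state is allowable, and (1) applies.
\end{proof}

\begin{lemma}\label{lem:two}
Let $B$ and $B'$ be disjoint bypasses along triples in a model $y$ of height $h$, not both on the same inactive tube. Then $v(y\sm B)=v(y\sm B')$.
\end{lemma}

\begin{proof}
If the tubes are different, both sides equal $v(y\sm(B\cup B'))$ by (V2) and (V0). Otherwise the two triples lie in a common annulus of the tube. Cut this annulus along a vertical line which extends the triple of $B$ and misses that of $B'$. Label each strand by its position at its left end, and let the triples have middle strands $p$ and $q$.

By (B) and (H), attaching $B$ joins the strands $p-2,p-1,p$ into a zigzag, with $p-1$ joined to $p$ at the left and to $p-2$ at the right. There are three cases.
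\begin{itemize}
\item If $q=p-1$, then attaching $B'$ creates a contractible curve. It lies on a convex surface in the complement of either bypass, so both values are $\bot$.
\item If $q=p$ or $q=p-2$, then each bypass is trivial once the other has been attached. Hence $y\sm B=y\sm B'$.
\item Otherwise each bypass still destabilizes the tube once the other has been attached, and both values equal $v(y\sm(B\cup B'))$.\qedhere
\end{itemize}
\end{proof}

The next two lemmas concern the dividing curve $\Gamma$ of one cell in an allowable state. A \emph{run} is a sequence of consecutive points of $\Gamma$ on a track containing no available triple.

\begin{lemma}\label{lem:run}
If $x_1,\dots,x_n$ is a run, numbered upward, then $\Gamma$, followed to the right from $x_n$, meets its points in the order
\[x_n,\ x_{n-2},\ x_{n-4},\ \dots,\ x_{n-3},\ x_{n-1}.\]
In particular, going to the right from $x_i$ with $i\geq3$, the next point of the run is $x_{i-2}$.
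\end{lemma}

\begin{proof}
For $n=3$ this restates that the triple is not available. Now add a point $x_{n+1}$. Going to the right from $x_n$, we meet $x_{n-1}$ before $x_{n+1}$. So $x_{n+1}$ comes last in the list above. Reversing the direction of $\Gamma$ gives the statement for $n+1$.
\end{proof}

The curve $\Gamma$ cuts the sphere into disks $R_+$ and $R_-$. A triple $\beta$ consists of one arc in each. Let $I(\beta)$ be the arc of $\Gamma$ between the ends of $\beta\cap R_+$ which does not contain the third point of $\beta$.

\begin{lemma}\label{lem:uturn}
Let $\beta$ be a triple disjoint from $k$ given tracks. If $n$ triples on these tracks interleave with $\beta$, then the tracks contain at least $n/2-2k$ available triples whose arc in $R_+$ has both ends in $I(\beta)$. These do not interleave with $\beta$.
\end{lemma}

\begin{proof}
Write $I=I(\beta)$. A track can enter or leave $I$ only by an arc in $R_-$, since its arcs in $R_+$ cannot cross $\beta$. Consider the maximal sequences $y_1,\dots,y_l$ of consecutive points of a track which lie in $I$. A triple which interleaves with $\beta$ has exactly one point in $I$. This cannot be its middle point, so it is an end of such a sequence. There are therefore at least $n/2$ sequences, of which at most $2k$ contain an end of a track.

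For any other sequence, let $y_0$ and $y_{l+1}$ be the neighboring points, which are not in $I$. The track enters and leaves through $R_-$, so $l$ is even. If $y_0,\dots,y_{l+1}$ were a run, then by Lemma \ref{lem:run} the points $y_0$ and $y_{l+1}$ would separate $y_1$ from $y_l$ on $\Gamma$. This is impossible, since $I$ is an arc. So some $y_j$ with $1\le j\le l$ is the middle of an available triple, and the arc of this triple in $R_+$ cannot leave $I$.
\end{proof}

It follows that among any $n$ available triples that make up all those on these tracks, at least $(n-4k)/3$ do not interleave with $\beta$.

Set $C_0=100(M+1)$. An allowable state is \emph{flexible} if its active tubes have more than $C_0$ available triples or more than three folds.

\begin{proposition}\label{prop:flexible}
In a flexible state $s$ of height $h$, all available triples have the same value. If a face move takes $s$ to an allowable state $s'$, then some available triple of $s'$ has this value. If $s$ admits a fatal move, then the value is $\bot$.
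\end{proposition}

\begin{proof}
\emph{Case 1: there are more than three folds on active tubes.} The bypass of an innermost one lies in a face, so it is disjoint from the bypass of any available triple. The first claim follows from Lemma \ref{lem:two}.

Consider a face move along an arc $\alpha$. Let $\gamma$ be innermost among the folds on active tubes which $\alpha$ does not meet. Let $\Delta$ be the half-disk cut off by a Legendrian arc just outside $\gamma$. It contains at most four chords, and attaching it to the tube amounts to attaching one bypass for each. So the common value is $v(y\sm\Delta)$.

If $\gamma$ is an innermost fold, we may take $\Delta$ disjoint from $\alpha$. Then $\Delta$ persists in $s'$, and if the move is fatal, the overtwisted disk misses $\Delta$. Both claims follow.

Otherwise $\alpha\subset\Delta$. Thicken $\Delta$ and attach it to the tube. By (R) and (H), the strands running once around the tube join the chord end $x$ on the right of $\Delta$ to the chord end $x+1$ on the left. This is how two copies of $\Delta$ are joined in $\partial(\Delta\times[0,1])$, whose dividing set is connected. Hence the two sides of $\Delta$, together with a band containing these strands, form a disk which meets the dividing set in a single arc. By (C2), a bypass attached in this disk is trivial or creates a contractible curve.

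Suppose that the move takes $\Delta$ to $\Delta'$. The layer between them is obtained from either one by attaching a bypass. If one of these attachments creates a contractible curve, then $y\sm\Delta$ and $y\sm\Delta'$ are both overtwisted. If both are trivial, then $y\sm\Delta=y\sm\Delta'$. In either case an innermost fold of $\Delta'$ has the required value.

Suppose instead that the move is fatal. The two bypasses along $\alpha$ cannot both be trivial, since the enlarged tube would then be standard and would contain an overtwisted disk. So $y\sm\Delta$ is overtwisted.

\smallskip
\emph{Case 2: there are more than $C_0$ available triples on active tubes.} Join two of these triples if they are disjoint and do not interleave. By Lemma \ref{lem:two}, joined triples have the same value. We claim that the resulting graph is connected.

If not, split the triples into non-empty sets $P$ and $Q$ with no edges between them and $|P|\geq|Q|$. Choose $\beta\in Q$ with $I(\beta)$ minimal under inclusion. At most four triples overlap $\beta$, and all other members of $P$ interleave with it. Delete $\beta$ from its track and apply Lemma \ref{lem:uturn} to the active tracks. We get an available triple $\sigma$, joined to $\beta$ and hence in $Q$, whose arc in $R_+$ has both ends in $I(\beta)$.

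If the third point of $\sigma$ is outside $I(\beta)$, then $I(\sigma)\subsetneq I(\beta)$, contrary to our choice. If it is inside, choose $\tau\in P$ which is disjoint from $\sigma$ and interleaves with $\beta$. It has only one point in $I(\beta)$, so it does not interleave with $\sigma$. Thus $\tau$ is joined to $\sigma$, a contradiction.

An available triple on an inactive tube fails to interleave with some available triple on an active tube, by the remark after Lemma \ref{lem:uturn}. So it too has the common value.

Now consider a face move with bypass $B$. By the same remark, more than $30(M+1)$ available triples on active tubes remain available after $B$ is removed. If the move is not fatal, their bypasses persist in $s'$. If it is fatal, apply the remark once more, to the bypass on the other side of the face. We obtain an available triple whose bypass misses the overtwisted disk, so its value is $\bot$.
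\end{proof}

\section{States with few destabilizations}\label{sec:few}

In this section $s$ is an allowable state with at most $C$ available triples and at most $C$ folds on its active tubes. We write $O(1)$ for a quantity bounded by a computable function of $C$, the decomposition, $\Gamma_\partial$ and $\mu$.

A \emph{band} is a maximal family of consecutive parallel chords joining two given sides, or the family of strands crossing one strip. In the filled setting we include the strips of $A_0$. There are $O(1)$ innermost chords, and hence $O(1)$ bands. A \emph{spiral} is an arc of a dividing curve which runs repeatedly through one cyclic sequence $D$ of bands, returning two positions lower each time when followed to the right. We call $D$ its \emph{type}.

\begin{lemma}\label{lem:spiral}
Apart from $O(1)$ chords and strands, the dividing curves of the cells consist of $O(1)$ spirals. These contain no folds, and each turn crosses tracks at most $M+C$ times.
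\end{lemma}

\begin{proof}
The active tracks are covered by at most $M+C$ maximal runs. Call a point where a dividing curve passes a side \emph{singular} if it lies on a fold, lies within three positions of the end of a run or of a band, or does not lie in $A_0$ or an active $A_e$. There are $O(1)$ singular points.

Follow a dividing curve from one singular point to the next. After at most $M+C$ steps it returns to some run. By Lemma \ref{lem:run}, it returns two positions lower. As it meets no singular point, it then continues parallel to the turn it has just made, and so on until the next singular point.
\end{proof}

Let $w_D$ be the total number of turns of type $D$, and let $w_e=2t_e$. In the filled setting let $w_0=2m$. Up to errors of size $O(1)$, these numbers satisfy the following \emph{matching equations}, in which passages are counted with the weights $w_D$:
\begin{itemize}
\item each band of chords is traversed equally often in the two adjacent cells;
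\item each strip of $A_e$ is traversed $w_e$ times, and each strip of $A_0$ is traversed $w_0$ times.
\end{itemize}
There are only finitely many possible systems of equations. By Hoffman's bound \cite{hof}, the vector $w$ is within $O(1)$ of an exact non-negative solution.

A chord is \emph{peripheral} at a boundary side $b$ if it joins the two interior sides adjacent to $b$.

\begin{lemma}\label{lem:peripheral}
In the fixed setting, there is an integer $n$ such that each boundary side has $n+O(1)$ peripheral chords. All but $O(1)$ chords are peripheral and lie, in both adjacent cells, on spirals which go around a single vertex.
\end{lemma}

\begin{proof}
Choose an origin for the positions on each side. The \emph{offset} of a band, seen from a cell, is the change in position across it, with positions increasing to the left of the direction of travel. It does not depend on the direction of travel. A band of chords has opposite offsets in its two cells. By (H), the offsets of the strips around an edge add up to $2$.

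Let a type $D$ pass through $k_D$ strips. By (R), one turn loses $k_D$ at corners, so the offsets along $D$ add up to $k_D-2$. Summing over an exact solution gives
\[\sum_D w_D(k_D-2)=2\sum_e w_e.\]
Put $a(D)=\sum(\pi-\theta)-2\pi$, where the sum runs over the strips of $D$. By (A1), an exact solution satisfies
\[\sum_D w_D\,a(D)=\pi\sum_D w_D(k_D-2)-2\pi\sum_e w_e=0.\]

Since $D$ contains no folds, it gives a closed walk without backtracking in the dual graph of its cell. Such a walk contains an embedded cycle. By (A2), $a(D)\geq0$, with equality only if $D$ goes once around a single vertex. So all other types have $w_D=O(1)$ in our state.

Consequently, two boundary sides of one polygon in $\partial X$ have the same number of peripheral chords up to $O(1)$. Since $\partial X$ is connected, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:slopes}
One can compute a finite set $E$ of slopes, and for each $\mu\notin E$ a number $m_0$, such that in the filled setting every allowable state with $m>m_0$ is flexible.
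\end{lemma}

\begin{proof}
Take a state which is not flexible, and apply Lemma \ref{lem:spiral} with $C=C_0$. A middle turn of each type closes up to a simple closed curve on the boundary of its cell, and different types give disjoint curves. These curves have no folds, their arcs in each face are disjoint or parallel, and their lengths are at most $M+C_0$. This bound does not depend on $\mu$. An orientation of $\mu$ orients their arcs in $\partial X$ so that each boundary side is always crossed in the same direction.

There are finitely many systems of curves, with crossing directions, having these properties. For each, span the curves by disks and identify parallel arcs in the faces. As there are no folds, this gives a branched surface in $X$, as in \cite{fo}, whose boundary is an oriented train track.

Hatcher's argument \cite{hat} shows that two surfaces carried by it have oriented boundaries with algebraic intersection number zero. Namely, put both transverse to the fibers of its neighborhood; each arc of intersection then joins two boundary intersections of opposite sign. So the boundary classes of all carried surfaces lie on one line in $H_1(\partial X;\R)$, which we can compute. Let $E$ consist of the slopes of these lines and of the boundary sides.

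An exact solution of the matching equations with $w_0>0$ gives weights on one of these branched surfaces with boundary class $w_0\mu$. If $\mu\notin E$, there is no such solution. Hoffman's bound then gives $m=O(1)$.
\end{proof}

\section{Unwinding the cusp}\label{sec:cusp}

In this section we work in the fixed setting. Lemma \ref{lem:peripheral} leaves one way for a large state to have few destabilizations: it may spiral many times around the cusp. We introduce an operation which removes such spirals.

The \emph{depth} of a point on an interior side is the number of points of $\Gamma_t$ between it and a given end $\varepsilon$ of the edge. For each $\omega$ we will choose computable numbers $p(\omega)$ and $N(\omega)$, with $N(\omega)$ much larger than $\omega$ and $p(\omega)$.

An \emph{$\omega$-zone} in an allowable state consists of a meridian $c_\varepsilon$ in the tube for each end $\varepsilon$ of an edge. Let $Z_\varepsilon$ be the annulus containing $N(\omega)$ twists on either side of $c_\varepsilon$. We require these annuli to be disjoint and to satisfy two conditions.
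\begin{enumerate}
\item[(Z1)] Let $b$ be a boundary side joining $\varepsilon$ to $\varepsilon'$. On the two adjacent interior sides, the chords with an end in $Z_\varepsilon$ or $Z_{\varepsilon'}$ all belong to one band of peripheral chords at $b$. Its offset, measured from $c_\varepsilon$ and $c_{\varepsilon'}$, is at most $\omega$ in absolute value.
\item[(Z2)] Around each vertex of each cell, these chords form spirals.
\end{enumerate}
We call these the chords of the zone. The \emph{inner side} of the zone is the part of each tube between its two meridians, and the rest is the \emph{outer side}.

To \emph{shorten} the zone, delete $p(\omega)$ twists from each $Z_\varepsilon$ and $2p(\omega)$ chords from each of these bands. This changes the dividing curve of each cell by Dehn twists. So the new state is allowable, and the cyclic order of the remaining points is unchanged.

\begin{lemma}\label{lem:zone}
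For suitable $p(\omega)$ and $N(\omega)$, each $\omega$-zone determines a computable class $u\in H^1(\partial X;\Z)$ with the following properties. If $u=0$, the contact structure on $X$ has peripheral torsion. If $u\neq0$, shortening the zone gives an equivalent contact structure on $X$.
\end{lemma}

\begin{proof}
Write $\partial X=\R^2/\Lambda$. For $u\in\operatorname{Hom}(\Lambda,\Z)$, let $Y_u$ be the quotient of $(\R^3,\ker(\cos z\,dx-\sin z\,dy))$ by the action
\[\lambda\cdot(q,z)=(q+\lambda,\ z+2\pi u(\lambda)).\]
The vertical lines over the vertices of the tiling are Legendrian. The vertical surfaces over the boundary sides are convex, and their dividing sets are bands. After rounding corners, the prism over each polygon is itself a standard neighborhood of a vertical line. We see its boundary from the inside, so by (H) its dividing curves return two positions lower when followed to the right. That is, they are spirals.

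Compare the zone with $Y_0$, letting $z$ increase with depth. The two patterns differ only in the offsets of their bands. The differences are even, since chords respect the signs of regions. By (Z2), they add up to zero around each polygon. So half of these differences is a cocycle, and its class is $u$. The pattern of the zone, continued periodically, is that of $Y_u$.

We may therefore build the contact structure of the state by using $Y_u$ for the tubes, faces and prisms of the zone, and filling the rest of each cell with tight balls. The cells obtained are tight, since they consist of tight balls glued along convex disks with one dividing arc. If $N(\omega)$ is large, $X$ thus contains a slab
\[\{\,|z-2\pi u(q)-c|\le 4\pi p(\omega)\,\}\subset Y_u,\]
where $u$ is extended linearly. If $u=0$, this is peripheral torsion.

Let $u\neq0$. Its size is bounded in terms of $\omega$, so we can choose $p(\omega)$ to lie in the image of every such $u$, say $p(\omega)=u(\lambda)$. Shortening removes the layer between a middle torus of the slab and its translate by $2\pi p(\omega)$ in the $z$ direction. In $Y_u$, this translation equals horizontal translation by $-\lambda$. The latter is the time-one map of a contact flow transverse to the torus. So the layer is part of an invariant neighborhood of a convex torus. Removing it changes the contact structure by a diffeomorphism supported in the slab, that is, by a Dehn twist up to isotopy.
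\end{proof}

Say that a triple or the arc of a face move \emph{spares} a zone if it misses the chords of the zone and, in the case of a triple, is more than $100$ positions along its tube from all their ends. Two zones are \emph{independent} if the ends of their chords are more than $100$ positions apart.

The depths of the two ends of a peripheral chord differ by at most the number of chord ends on its boundary side, plus twice the number of folds it encloses. So Lemma \ref{lem:peripheral} gives the following statement, with a constant $\omega_0$ depending only on $\Gamma_\partial$.

\begin{enumerate}
\item[$(*)$] Let a state have at most $C$ available triples and at most $C$ folds on its active tubes, and height large compared with $C$ and $\omega$. Then any interval of depths of length $n/10$ in $[0,n]$ contains an $\omega$-zone, provided that $\omega\geq\omega_0+2j$, where $j$ bounds the number of folds at smaller depth. The zone can be chosen far from any prescribed bounded number of points.
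\end{enumerate}

Suppose that no available triple spares a given $\omega$-zone. Then all available triples, and so all innermost folds, lie within a bounded distance of the zone. A fold cannot enclose or end at a point of $Z_\varepsilon$ on its own side. Hence all folds lie within a bounded distance of the zone as well. So there are at most $C(\omega)$ available triples and at most $C(\omega)$ folds, for a computable function $C(\omega)$. Put
\[\omega_1=\omega_0+2C_0,\qquad \omega_2=\omega_1+2C(\omega_1).\]
Every $\omega_1$-zone is called \emph{admissible}, and so is every $\omega_2$-zone with no available triple on its inner side. The \emph{value} of an admissible zone is $\bot$ if $u=0$, and is the value of the shortened model otherwise. In this section we impose one more condition on valuations.

\begin{enumerate}
\item[(V3)] If an allowable state of $y$ has an admissible zone, then $v(y)$ is the value of the zone.
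\end{enumerate}

\begin{proposition}\label{prop:fixed}
There is a computable $h_0$ such that, for $h>h_0$, every valuation below $h$ satisfying {\rm(V3)} extends uniquely to height $h$, still satisfying {\rm(V1)--(V3)}.
\end{proposition}

\begin{proof}
Let $s$ be an allowable state of height $h$. We first record three cases in which operations commute.

(a) \emph{An available triple which spares an admissible zone has the same value as the zone.} Removing the bypass changes $\Gamma_t$ by a twist in a short annulus about the triple. Straighten the dividing set there and drag the faces along. This alters the state only next to that annulus, in a way which depends only on the triple, so it commutes with shortening.

If the altered state is not allowable, then neither is its shortening, and both values are $\bot$. Otherwise the zone survives in the altered state, and we claim that it is still admissible. There is nothing to check for an $\omega_1$-zone. For an admissible $\omega_2$-zone, the triple is on the outer side. All changes then occur in the disks which the spirals of the zone cut off around the vertices. Each of these disks meets the dividing curve in one arc, so the cyclic order of the points on the inner side is unaffected. Now (V2) and (V3) give the claim.

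(b) \emph{Independent admissible zones have the same value.} Each remains admissible, with the same class $u$, when the other is shortened. Apply (V3).

(c) \emph{Let a face move spare an $\omega_1$-zone. If the move is not fatal, the zone has the same value before and after it. If the move is fatal, that value is $\bot$.} Indeed, shortening preserves cyclic orders, so the same move, fatal or not, can be made in the shortened state.

\smallskip
We now show that all available triples and admissible zones of $s$ have one value. For the triples, this is Proposition \ref{prop:flexible} if $s$ is flexible. If it is not, $(*)$ gives an $\omega_1$-zone spared by all of them, and (a) applies.

Let $Z$ be an admissible zone which no available triple spares. All available triples and folds are then near $Z$, and their number is bounded by $C(\omega_1)$ or $C(\omega_2)$. We find an admissible zone $Z'$ which is independent of $Z$ and is spared by every available triple.
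\begin{itemize}
\item If $Z$ has depth greater than $n/2$, use $(*)$ to find $Z'$ at depth less than $n/4$. There are no folds at smaller depth, so we can take an $\omega_1$-zone.
\item If $Z$ is an $\omega_1$-zone of depth at most $n/2$, use $(*)$ to find an $\omega_2$-zone near depth $3n/4$. It has no available triple on its inner side.
\item If $Z$ is an admissible $\omega_2$-zone of depth at most $n/2$, there are no folds on its inner side. Its bands therefore continue to depth $n-O(1)$. Move all the meridians $c_\varepsilon$ inward by the same number of twists, to a depth near $3n/4$. The offsets do not change, so this is an admissible $\omega_2$-zone.
\end{itemize}
By (a) and (b), if $s$ has an available triple, then every admissible zone has the value of the triples. If $s$ has none, then it has no folds. In that case $(*)$ shows that admissible zones exist and that any two are independent of a third, so (b) applies.

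Let $v(s)$ be the common value. It satisfies condition (1) of Lemma \ref{lem:extend}. Conditions (2) and (3) follow from Proposition \ref{prop:flexible} if $s$ is flexible, and from $(*)$ and (c) if it is not. The extension satisfies (V3) by construction. It is unique because every allowable state of height $h$ has an available triple or an admissible zone.
\end{proof}

By a \emph{collar} we mean a contact structure on $T^2\times[0,1]$ to be attached to $\partial X$. A stabilization of the core of a filling is given by a collar. So is a Dehn twist along the boundary.

\begin{theorem}\label{thm:finite}
Given finitely many two-component dividing sets $\Gamma^1,\dots,\Gamma^r$ on $\partial X$, one can compute finite sets $\mathcal Z_i$, each with a distinguished element $\bot$, and computable maps $\zeta$ from the contact structures on $X$ with dividing set $\Gamma^i$ to $\mathcal Z_i$, such that:
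\begin{enumerate}
\item if $\xi$ is overtwisted then $\zeta(\xi)=\bot$, and if $\zeta(\xi)=\bot$ then $\xi$ is overtwisted or has peripheral torsion;
\item if $\zeta(\xi)\neq\bot$, then $\zeta(\xi)=\zeta(\xi')$ if and only if $\xi$ and $\xi'$ are equivalent;
\item attaching a given collar from $\Gamma^i$ to $\Gamma^j$ induces a computable map $\mathcal Z_i\to\mathcal Z_j$ which fixes $\bot$.
\end{enumerate}
A representative of each element other than $\bot$ can be computed.
\end{theorem}

\begin{proof}
Choose all the constants above so that they work for every $\Gamma^i$. For each $i$, let $\sim$ be the equivalence relation on the models and $\bot$ generated by the identifications in (V1)--(V3).

By Proposition \ref{prop:fixed}, every model is related to $\bot$ or to a model of height at most $h_0$. Moreover, for any $h\geq h_0$, the restriction of $\sim$ to heights at most $h$ is generated by the relations among those heights. To see this, extend the valuation which sends each such model to its class under those relations.

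These relations can be computed. The tight models are listed by Theorem \ref{thm:honda}. As in the proof of Lemma \ref{lem:extend}, each relation which does not merely identify overtwisted models comes from an available triple or a zone in an allowable state. The model to which it leads is found by search. So there are finitely many classes, and the class of any model can be computed.

By Lemma \ref{lem:ft}, the class of a model depends only on the isotopy class of the contact structure on $X$, and it is the class of $\bot$ if that structure is overtwisted. Conversely, by Lemma \ref{lem:zone}, each generating relation either preserves the equivalence class on $X$, or joins $\bot$ to a structure which is overtwisted or has peripheral torsion.

Attaching a collar respects $\sim$. This is clear for (V1) and (V2). For (V3), prolong the edges and faces through the collar. If the resulting state is allowable, the zone is still admissible in it, because all changes are on its outer side; and shortening commutes with prolonging. If it is not allowable, then neither is the prolongation of the shortened state, and both are related to $\bot$.

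In particular, the group $\Z^2$ of Dehn twists acts on the finite set of classes and fixes $\bot$. We find the action of its two generators by search, and let $\mathcal Z_i$ be the set of orbits. Properties (1)--(3) follow.
\end{proof}

\section{Deciding equivalence and tightness}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:knots}]
First take two Legendrian knots, and let $(X,\xi)$ and $(X',\xi')$ be the exteriors of standard neighborhoods. Since the ambient manifolds are tight, the exteriors are tight and have no peripheral torsion.

A contactomorphism between the knots exists if and only if there is an orientation-preserving diffeomorphism $f:X\to X'$ which respects the oriented meridians and the convex boundaries, and for which $f_*\xi$ is equivalent to $\xi'$. By Mostow--Prasad rigidity and Waldhausen's theorem, there are finitely many isotopy classes of diffeomorphisms $X\to X'$. They are the combinatorial isomorphisms of the canonical decompositions, and they can be computed; see \cite{ep,weeks,kup}.

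Discard those which do not respect the orientations, the oriented meridians and the dividing slopes. Each remaining class has a representative which matches the convex boundaries, and this is unique up to Dehn twists. By Theorem \ref{thm:finite}, neither $\zeta(f_*\xi)$ nor $\zeta(\xi')$ is $\bot$, and they agree exactly when the two structures are equivalent.

Now take null-homologous transverse knots $T$ and $T'$. Find a Seifert surface for each, and choose $n$ satisfying the inequality of Proposition \ref{prop:transverse} for both, and so negative that we have Legendrian approximations $L$ and $L'$ with $tb=n$. A contactomorphism taking $L$ to $L'$ takes $T$ to a knot transversely isotopic to $T'$. Conversely, one taking $T$ to $T'$ takes $L$ to an approximation of $T'$ with $tb=n$, and this is isotopic to $L'$ by the proposition. So the Legendrian algorithm answers the question.
\end{proof}

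\begin{proof}[Proof of Theorem \ref{thm:closed}]
Take $E$ and $m_0$ from Lemma \ref{lem:slopes}, enlarging $m_0$ if necessary, and work in the filled setting. Let $\mathcal X_m$ be the set of equivalence classes of contact structures on $X$ with parameter $m$. Call a function on a union of these sets \emph{consistent} if it is invariant under stabilizing the core and takes the value $\bot$ on overtwisted structures.

We claim that for $m>m_0$, a consistent function $v$ on $\mathcal X_0\cup\dots\cup\mathcal X_{m-1}$ extends consistently to $\mathcal X_m$. It defines a valuation on the models with parameter less than $m$. Every allowable state with parameter $m$ is flexible. So Proposition \ref{prop:flexible} and Lemma \ref{lem:extend} extend the valuation to all models with parameter $m$, by induction on $|t|$.

By Lemma \ref{lem:ft}, the extension depends only on the isotopy class of the contact structure on $X$, and is $\bot$ if that is overtwisted. A bypass which destabilizes the core can be placed along a triple of a boundary side, and the edges can be chosen to miss it. So the extension is invariant under stabilizing the core, by (V2).

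Every tight structure with parameter $m$ is such a stabilization. Indeed, each of its states has an available triple, and the edges can be destabilized only finitely many times. Dehn twists commute with stabilization of the core, so the extension is constant on equivalence classes. This proves the claim. The same observation shows that every tight structure on $X(\mu)$ has a Legendrian core with parameter at most $m_0$.

Now choose $m_1\geq m_0$ so large that the contact structures we are given have Legendrian cores with parameters at most $m_1$. Apply Theorem \ref{thm:finite} to the dividing sets with $0\le m\le m_1$. Form a finite graph on the union of the sets $\mathcal Z_m$, with their elements $\bot$ identified, by joining each vertex with $m<m_1$ to its two stabilizations.

Sending a contact structure on $X$ to its component in this graph is a consistent function, so it extends to all $m$. By Lemma \ref{lem:ft}, overtwisted structures on $X(\mu)$ therefore lie in the component of $\bot$, and isotopic structures on $X(\mu)$ lie in the same component.

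Conversely, by Theorem \ref{thm:finite}, a vertex other than $\bot$ determines an isotopy class of contact structures on $X(\mu)$, and adjacent vertices of this kind determine the same class. Any structure on $X$ which is sent to $\bot$ becomes overtwisted in $X(\mu)$. Hence the components not containing $\bot$ are in bijection with the isotopy classes of tight contact structures on $X(\mu)$. We can compute these components, a representative of each, and the component of any given contact structure. This gives (1), (2) and (3).
\end{proof}

\begin{thebibliography}{99}

\bibitem{bald} J.~A. Baldwin, \emph{Comultiplication in link Floer homology and transversely nonsimple links}, Algebr. Geom. Topol. \textbf{10} (2010).

\bibitem{bm} J.~S. Birman and W.~W. Menasco, \emph{Stabilization in the braid groups II: Transversal simplicity of knots}, Geom. Topol. \textbf{10} (2006).

\bibitem{cgh} V. Colin, E. Giroux and K. Honda, \emph{Finitude homotopique et isotopique des structures de contact tendues}, Publ. Math. IH\'ES \textbf{109} (2009).

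\bibitem{cm} J. Conway and H. Min, \emph{Classification of tight contact structures on surgeries on the figure-eight knot}, Geom. Topol. \textbf{24} (2020).

\bibitem{dg} F. Ding and H. Geiges, \emph{Handle moves in contact surgery diagrams}, J. Topol. \textbf{2} (2009).

\bibitem{dp1} I. Dynnikov and M. Prasolov, \emph{Bypasses for rectangular diagrams. Proof of Jones' conjecture and related questions}, arXiv:1206.0898.

\bibitem{dp2} I. Dynnikov and M. Prasolov, \emph{An algorithm for comparing Legendrian knots}, arXiv:2309.05087.

\bibitem{el} Y. Eliashberg, \emph{Contact 3-manifolds twenty years since J. Martinet's work}, Ann. Inst. Fourier \textbf{42} (1992).

\bibitem{ep} D.~B.~A. Epstein and R.~C. Penner, \emph{Euclidean decompositions of noncompact hyperbolic manifolds}, J. Differential Geom. \textbf{27} (1988).

\bibitem{efm} J. Epstein, D. Fuchs and M. Meyer, \emph{Chekanov--Eliashberg invariants and transverse approximations of Legendrian knots}, Pacific J. Math. \textbf{201} (2001).

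\bibitem{et} J.~B. Etnyre, \emph{Neighborhoods of transverse knots and destabilizations}, arXiv:2512.15651.

\bibitem{eh1} J.~B. Etnyre and K. Honda, \emph{Knots and contact geometry I: torus knots and the figure eight knot}, J. Symplectic Geom. \textbf{1} (2001).

\bibitem{eh2} J.~B. Etnyre and K. Honda, \emph{Cabling and transverse simplicity}, Ann. of Math. \textbf{162} (2005).

\bibitem{fo} W. Floyd and U. Oertel, \emph{Incompressible surfaces via branched surfaces}, Topology \textbf{23} (1984).

\bibitem{ft} D. Fuchs and S. Tabachnikov, \emph{Invariants of Legendrian and transverse knots in the standard contact space}, Topology \textbf{36} (1997).

\bibitem{ghi} P. Ghiggini, \emph{Ozsv\'ath--Szab\'o invariants and fillability of contact structures}, Math. Z. \textbf{253} (2006).

\bibitem{gir} E. Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv. \textbf{66} (1991).

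\bibitem{hat} A. Hatcher, \emph{On the boundary curves of incompressible surfaces}, Pacific J. Math. \textbf{99} (1982).

\bibitem{hof} A.~J. Hoffman, \emph{On approximate solutions of systems of linear inequalities}, J. Res. Nat. Bur. Standards \textbf{49} (1952).

\bibitem{h1} K. Honda, \emph{On the classification of tight contact structures I}, Geom. Topol. \textbf{4} (2000).

\bibitem{glue} K. Honda, \emph{Gluing tight contact structures}, Duke Math. J. \textbf{115} (2002).

\bibitem{kup} G. Kuperberg, \emph{Algorithmic homeomorphism of 3-manifolds as a corollary of geometrization}, Pacific J. Math. \textbf{301} (2019).

\bibitem{lack} M. Lackenby, \emph{Word hyperbolic Dehn surgery}, Invent. Math. \textbf{140} (2000).

\bibitem{not} L. Ng, P. Ozsv\'ath and D. Thurston, \emph{Transverse knots distinguished by knot Floer homology}, J. Symplectic Geom. \textbf{6} (2008).

\bibitem{ost} P. Ozsv\'ath, Z. Szab\'o and D. Thurston, \emph{Legendrian knots, transverse knots and combinatorial Floer homology}, Geom. Topol. \textbf{12} (2008).

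\bibitem{riv} I. Rivin, \emph{A characterization of ideal polyhedra in hyperbolic 3-space}, Ann. of Math. \textbf{143} (1996).

\bibitem{th} A. Thompson, \emph{Thin position and the recognition problem for $S^3$}, Math. Res. Lett. \textbf{1} (1994).

\bibitem{weeks} J. Weeks, \emph{Convex hulls and isometries of cusped hyperbolic 3-manifolds}, Topology Appl. \textbf{52} (1993).

\end{thebibliography}

\end{document}
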